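\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\gp}{\varphi}

\title[Large deviations for a driven reaction model]{Large deviations of the currents for an asymmetric exclusion process with creation and annihilation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a large deviation principle for the density and the currents of a one-dimensional lattice gas in which an asymmetric exclusion process, in the hyperbolic scaling, is coupled to a Glauber dynamics with arbitrary positive local rates. The rate function is the sum of an entropy production of Jensen--Varadhan type and of a Poissonian cost for the reactions. The bounds match at every trajectory, and the rates need not be concave or monotone. An explicit functional for the density follows.
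\end{abstract}

\maketitle

\section{Introduction}

Far from equilibrium, large deviation functionals take over the role of the thermodynamic potentials. For diffusive lattice gases they are computed by a well established method \cite{KOV,KL}. Strongly driven systems are less understood. In the hyperbolic scaling, the asymmetric simple exclusion process (ASEP) converges to the entropy solution of Burgers' equation \cite{R}. Jensen and Varadhan \cite{J,V} found that the deviations are the non-entropic weak solutions, and that their cost should be the positive part of the entropy production. For the totally asymmetric process they proved the upper bound, and a lower bound at special solutions which was extended in \cite{Vi}. Related bounds for viscous and stochastic conservation laws are in \cite{BBMN,M}. Using exact formulas, Quastel and Tsai \cite{QT} obtained a full principle for the totally asymmetric process, with a relaxation of the Jensen--Varadhan functional as rate function. All these works concern conservative dynamics.

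\medskip

Creation and annihilation of particles have been treated when the transport is diffusive \cite{JLV,BL,LT}, the general lower bound being proved there for concave rates. Driven transport with attachment and detachment is a standard model for molecular motors \cite{PFF}. Its macroscopic equation is a balance law (see \cite{XZ} for a derivation in a related setting),
\begin{equation}\label{hydro}
\partial_t\rho+\partial_x\big(\rho(1-\rho)\big)=C(\rho)-A(\rho).
\end{equation}
To our knowledge, no large deviation principle is known for a dynamics of this kind. In this paper we establish one on the torus, for any nearest neighbour asymmetry and any positive local flip rates.

\medskip

We start from the idea of Bodineau and Lagouge \cite{BL}. Together with the density, they record the conservative current and the current due to the reactions. The cost then splits into one term for each mechanism, and an $L^1$ contraction allows rough controls to be approximated by regular ones. Here the density, the integrated current $Q$ and the creation and annihilation currents $k^\pm$ are related by
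$$
\partial_t\rho+\partial_x\partial_tQ=k,\qquad k=k^+-k^-,
$$
and we show that the rate function is again a sum,
$$
I=I_1(\rho,k)+I_2(\rho,k^+,k^-).
$$
The term $I_2$ is Poissonian. The term $I_1$ measures the entropy production which the source $k$ does not account for.

\medskip

The diffusive proof cannot be transposed. Non-entropic shocks are not produced by a weak drift, so there is no controlled equation to which a contraction argument could be applied. The conservative theory does not apply either: the flips destroy the ordering of the height functions, and the source is merely in $L\log L$. We replace the drift by a \emph{flow}, the macroscopic limit of the action of the exclusion clocks on all initial profiles at once. The clocks pay $I_1$ to produce a flow, and the flips, conditionally on the clocks, pay $I_2$. The link between the two is an $L^1$ contraction which holds for every flow (Lemma \ref{contraction}).

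Several ingredients are borrowed. Studying the whole random evolution, rather than one solution, is the point of view of \cite{DDV}. Time reversal is the classical way of pricing a non-entropic shock \cite{J,V}, and treating separately the regions of positive and negative entropy production is the strategy of \cite{BBMN}. The functionals $[\,\cdot\,]_n$ below extend a quantity used in \cite{BM}. Lemma \ref{oneentropy} adapts an argument of \cite{DOW}, see also \cite{LO}. We need the estimates on the exclusion clocks in a form which is uniform in the initial profile and tolerates a source, so we prove them in full.

The model and the results are presented in Section \ref{sec:results}. Flows and local equilibrium are the subject of Section \ref{sec:flows}. Sections \ref{sec:upper} and \ref{sec:lower} contain the upper and the lower bound, and Section \ref{sec:density} the density large deviations. Two stability results for weak solutions are proved in the Appendix.

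\section{Notations and Results}\label{sec:results}

\subsection{The microscopic dynamics}

Fix $T>0$, rates $p_+>p_-\geq0$ normalised by $p_+-p_-=1$, and a strictly positive local function $c$ on $\{0,1\}^\Z$. We consider the Markov process on $\{0,1\}^{\Z/N\Z}$ with generator
\begin{align*}
L_NF(\eta)={}&N\sum_x\big[p_+\eta_x(1-\eta_{x+1})+p_-\eta_{x+1}(1-\eta_x)\big]\big[F(\eta^{x,x+1})-F(\eta)\big]\\
&+\sum_xc(\theta_x\eta)\big[F(\eta^x)-F(\eta)\big].
\end{align*}
Here $\theta_x$ is the shift, $\eta^{x,x+1}$ is obtained by exchanging two sites and $\eta^x$ by flipping one. We use the graphical construction. Each bond carries two Poisson \emph{clocks}, of rates $Np_+$ and $Np_-$, and a ring triggers a jump in the corresponding direction if this jump is allowed. Given the clocks, the flips are generated with independent randomness. The law of the process is denoted by $\p$.

Let $\T=\R/\Z$ and let $\cP$ be the set of measurable profiles $v:\T\to[0,1]$. For $z\in L^1(\T)$ and an arc $B$ set
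$$
\|z\|_{*,B}=\sup_{\text{arcs }D\subset B}\Big|\int_Dz\Big|,\qquad
[z]_n=\sup\Big\{\int_Dz:\ D\text{ a union of at most $n$ arcs}\Big\},
$$
and $\|z\|_*=\|z\|_{*,\T}$. The norm $\|\cdot\|_*$ metrises the weak topology on $\cP$, which is compact. As $n\to\infty$, $[z]_n$ increases to $\|z_+\|_1$. The closed arc of centre $x$ and radius $r$ is $B(x,r)$.

A configuration is identified with the profile equal to $\eta_x$ on $[x/N,(x+1)/N)$, and $\rho^N_t$ is the profile at time $t$. The conservative current $Q^N_t$ is the piecewise linear function whose value at $x/N$ is $N^{-1}$ times the net number of jumps from $x-1$ to $x$ up to time $t$. The measure $K^{+,N}$ on $[0,T]\times\T$ has an atom of mass $1/N$ at $(t,x/N)$ for each creation at time $t$ and site $x$. The measure $K^{-,N}$ records the annihilations in the same way. We study
$$
X^N=(\rho^N,Q^N,K^{+,N},K^{-,N})\in\cE=D\big([0,T];\cP\times C(\T)\big)\times\mathcal M\times\mathcal M,
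$$
with the Skorohod topology on the first factor and the weak topology on the space $\mathcal M$ of finite measures. The initial configurations are deterministic and converge in $\cP$ to an arbitrary profile $\gamma$.

\subsection{The results}

Let $\nu_\alpha$ be the Bernoulli product measure of density $\alpha$. The mean creation and annihilation rates are
$$
C(\alpha)=\nu_\alpha\big(c\,(1-\eta_0)\big)=(1-\alpha)c_+(\alpha),\qquad A(\alpha)=\nu_\alpha(c\,\eta_0)=\alpha\, c_-(\alpha),
$$
where $c_\pm$ are polynomials with values in $[\min c,\max c]$. The flux, the entropy and the entropy flux are
$$
f(\alpha)=\alpha(1-\alpha),\qquad h(\alpha)=\alpha\log2\alpha+(1-\alpha)\log2(1-\alpha),\qquad g=fh'-\alpha .
$$
They are continuous on $[0,1]$, and $g'=h'f'$. We write
$$
H(v)=\int_\T h(v),\qquad \sigma(u)=\partial_th(u)+\partial_xg(u),
$$
the latter in the sense of distributions. The symbol $\iint$ stands for the integral on $[0,T]\times\T$, and $0\cdot\infty=0$.

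A \emph{path with source $k$} is a triple $(u,Q,k)$ with $u\in C([0,T];\cP)$, $Q$ continuous, $Q_0=0$, $k\in L^1([0,T]\times\T)$ and
\begin{equation}\label{conservation}
u_t=u_0-\partial_xQ_t+\int_0^tk_s\,ds .
\end{equation}
We write $Q_{s,t}=Q_t-Q_s$. Let $\cA$ be the set of $X=(\rho,Q,K^+,K^-)\in\cE$ such that
\begin{itemize}
\item $K^\pm=k^\pm dt\,dx$, and $(\rho,Q,k)$ is a path with source $k=k^+-k^-$ and $\rho_0=\gamma$;
\item $\partial_tQ=f(\rho)$;
\item $k^+h'(\rho)$ and $k^-h'(\rho)$ are integrable.
\end{itemize}
For $X\in\cA$ let $\mu=\sigma(\rho)-h'(\rho)k$ and
\begin{align}
I_1(\rho,k)&=\sup\big\{\langle\mu,\gp\rangle:\ \gp\in C^1_c((0,T)\times\T),\ 0\le\gp\le1\big\},\label{I1}\\
I_2(\rho,k^+,k^-)&=\iint\Phi\big(k^+\,|\,C(\rho)\big)+\Phi\big(k^-\,|\,A(\rho)\big),\label{I2}
\end{align}
where $\Phi(y|z)=y\log(y/z)-y+z$. The rate function is $I=I_1+I_2$ on $\cA$ and $I=+\infty$ elsewhere.

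If $I_1<\infty$, then $\mu$ is a measure whose positive part $\mu^+$ has mass $I_1$. Testing against functions of time only shows that $\mu^-$ is finite too.

\begin{thm}\label{upper}
The function $I$ has compact level sets and, for every closed set $\mathcal F\subset\cE$,
$$
\limsup_{N\to\infty}\frac1N\log\p(X^N\in\mathcal F)\le-\inf_{\mathcal F}I .
$$
\end{thm}

\begin{thm}\label{lower}
For every open set $\mathcal O\subset\cE$,
$$
\liminf_{N\to\infty}\frac1N\log\p(X^N\in\mathcal O)\ge-\inf_{\mathcal O}I .
$$
\end{thm}

\begin{rem}
Suppose that $\rho$ is piecewise smooth. Then $\mu$ is carried by the jump curves. A jump from $\rho_-$ on the left to $\rho_+$ on the right costs nothing if $\rho_-<\rho_+$, and otherwise it costs
$$
g(\rho_+)-g(\rho_-)-(1-\rho_--\rho_+)\big(h(\rho_+)-h(\rho_-)\big)
$$
per unit time. In particular, the reactions cannot make a non-entropic shock cheaper.
\end{rem}

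\begin{thm}\label{density}
The density $\rho^N$ satisfies a large deviation principle in $D([0,T];\cP)$, with speed $N$ and a good rate function $\mathcal I$. If $\rho$ is continuous in time, $\rho_0=\gamma$, and $k=\partial_t\rho+\partial_xf(\rho)$ and $kh'(\rho)$ are in $L^1$, then
$$
\mathcal I(\rho)=I_1(\rho,k)+\iint\Big\{C+A-\sqrt{k^2+4AC}+k\log\frac{k+\sqrt{k^2+4AC}}{2C}\Big\},
$$
with $A=A(\rho)$ and $C=C(\rho)$. In all other cases $\mathcal I(\rho)=+\infty$.
\end{thm}

\section{Limiting flows and local equilibrium}\label{sec:flows}

We shall often work along subsequences of $N$. Events $F_N$ \emph{cost at most} $\Theta$ if $\liminf N^{-1}\log\p(F_N)\ge-\Theta$. They are \emph{negligible} if $N^{-1}\log\p(F_N)\to-\infty$.

The following \emph{selection principle} will be used repeatedly. Suppose that the $F_N$ cost at most $\Theta<\infty$ and that, on $F_N$, a random variable $Y_N$ lies within $o(1)$ of a fixed compact set. Then, along a subsequence, there are events $F_N'\subset F_N$ which cost at most $\Theta$ and on which $Y_N$ converges uniformly to a deterministic limit. To see this, cover the compact set by finitely many small balls, keep the most likely one, and use a diagonal argument.

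We set $V=3(p_++p_-)$ and $\tau_0=1/(8V)$. The letters $M,M'$ denote constants which may change from line to line.

\subsection{Coupling estimates}

\begin{lem}\label{coupling}
Let $\eta,\eta'$ be two evolutions built from the same clocks, each with arbitrary flips, and let $Q,Q'$ be their conservative currents.

\emph{(i)} If there is no flip during $(s,t]$, then $[\eta_t-\eta'_t]_n\le[\eta_s-\eta'_s]_n$ for all $n$.

\emph{(ii)} There are $\eps_N\to0$ and events $\cC_N$, depending only on the clocks and with negligible complements, on which
$$
|Q_{s,t}(x)-Q'_{s,t}(x)|\le\|\eta_s-\eta'_s\|_{L^1(B)}+\frac1N\#\{\text{flips in }(s,t]\times B\}+\eps_N
$$
for all $x$ and $0\le t-s\le\tau_0$, where $B=B(x,V(t-s)+\eps_N)$.
\end{lem}

\begin{proof}
A discrepancy is a site where $z=\eta-\eta'$ is not zero, and it carries the sign of $z$. A ring either changes neither $z$ nor $Q-Q'$, or moves exactly one discrepancy across its bond. In the second case the target site holds no discrepancy, or one of the opposite sign, and then both disappear. The difference of the currents through the bond changes by the product of the sign and the direction of the move.

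In particular, if the pair $(z_x,z_{x+1})$ changes, it becomes $(0,z_x+z_{x+1})$ or $(z_x+z_{x+1},0)$. The sum of $z$ over a union of $n$ arcs after the ring therefore equals its sum before the ring over the same set, with at most one endpoint moved by one site. This proves (i).

A flip creates or removes one discrepancy. Follow each discrepancy from time $s$, or from its creation. Its net number of crossings of the bond at $x$ is bounded in absolute value by the number of its journeys from $B^c$ to this bond, plus one if it starts in $B$. Different journeys use different rings. It thus suffices to show, for fixed $\eps>0$ and $B=B(x,V(t-s)+\eps)$, that the existence of $\eps N$ such journeys is negligible.

Round $s$ down and $t$ up to multiples of $\eps/(2V)$, and let $\vartheta\geq \eps/(2V)$ be the length of the new interval. A journey contains a chain of $L=\lfloor VN\vartheta\rfloor-2$ time-ordered rings, one on each of the $L$ bonds preceding $x$ on one side. The expected number of such chains is
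$$
2\,\frac{(N(p_++p_-)\vartheta)^L}{L!}\le2\,(0.95)^L
$$
for large $N$, since $e/3<0.95$. By the formula for the factorial moments of a Poisson process, the probability of finding $n$ disjoint chains is at most the $n$-th power of this quantity. For $n\geq \eps N$ this is exponentially small in $N^2$. A union bound over the bonds and the time grid concludes the proof.
\end{proof}

Let $S^N_{s,t}\eta$ and $j^N_{s,t}[\eta]$ be the configuration and the current produced by the clocks alone during $(s,t]$, starting from $\eta$. Thus $S^N_{s,t}\eta=\eta-\partial_xj^N_{s,t}[\eta]$. On $\cC_N$, for $t-s\le\tau_0$,
\begin{equation}\label{microloc}
\big|j^N_{s,t}[\eta](x)-j^N_{s,t}[\eta'](x)\big|\le4\|\eta-\eta'\|_{*,B(x,V(t-s))}+o(1).
\end{equation}
Indeed, let $\eta''$ be equal to $\eta'$ on the arc $B$ of Lemma \ref{coupling} and to $\eta$ elsewhere. Up to $o(1)$, its current is that of $\eta'$ at $x$ and that of $\eta$ at $x+1/2$. By conservation of mass on $[x,x+1/2]$ and by (i), the currents of $\eta$ and $\eta''$ at $x$ differ by at most $2\|\eta-\eta''\|_*+o(1)$. Finally $\|\eta-\eta''\|_*\le 2\|\eta-\eta'\|_{*,B}+o(1)$.

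\subsection{Flows}

\begin{definition}
A \emph{flow} is a family of maps $j_{s,t}:\cP\to C(\T)$, $0\le s\le t\le T$, such that $S_{s,t}v:=v-\partial_xj_{s,t}[v]$ belongs to $\cP$, $j_{s,t}[0]=0$, and
\begin{gather}
j_{r,t}[v]=j_{r,s}[v]+j_{s,t}[S_{r,s}v],\qquad [S_{s,t}v-S_{s,t}w]_n\le[v-w]_n,\label{P1}\\
\big|j_{s,t}[v](x)-j_{s,t}[w](x)\big|\le4\|v-w\|_{*,B(x,V(t-s))}\qquad\text{if }t-s\le\tau_0.\label{P2}
\end{gather}
The maps $t\mapsto S_{s,t}v$ are the \emph{orbits} of the flow.
\end{definition}

For a flow, $|j_{s,t}|\le8V(t-s)$, and $S_{s,t}$ is a contraction in $L^1$. By \eqref{P2}, the restriction of $S_{s,t}v$ to an arc depends only on the values of $v$ within distance $V\tau$ of this arc, where $\tau=t-s\le\tau_0$. Hence
\begin{equation}\label{L1loc}
\|S_{s,t}v-S_{s,t}w\|_{L^1(B(x,r))}\le\|v-w\|_{L^1(B(x,r+V\tau))}.
\end{equation}
Flows are equicontinuous in $(s,t,v,x)$, so they form a compact set for uniform convergence. By Lemma \ref{coupling}, \eqref{microloc} and the Arzel\`a--Ascoli theorem, on $\cC_N$ the family $j^N$ is within $o(1)$ of this set, uniformly in $s,t,\eta,x$.

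We say that a flow $j$ is \emph{realised at cost} $\Theta$ if, along a subsequence, $j^N\to j$ uniformly on clock events $E_N\subset\cC_N$ which cost at most $\Theta$. By the selection principle, any clock events of finite cost contain events which realise a flow at the same cost.

Let $w=p_+\eta_0(1-\eta_1)-p_-\eta_1(1-\eta_0)$, so that $\nu_\alpha(w)=f(\alpha)$. For a local function $\psi$ we write $\psi^N(t,y)=\psi(\theta_{\lfloor Ny\rfloor}\eta_t)$. With or without flips, for $\gp\in C(\T)$ and $\delta>0$, the event
\begin{equation}\label{mart}
\Big|\int\gp\,Q^N_{s,t}-\int_s^t\!\!\int\gp\,w^N\Big|>\delta
\end{equation}
is negligible. Indeed, up to $o(1)$ the difference is a martingale whose jumps have size $O(N^{-2})$ and total rate $O(N^2)$.

\begin{lem}\label{cost}
Let $j$ be realised at cost $\Theta$. For non-overlapping intervals $[s_i,t_i]$, profiles $v_i$ and a constant $\kappa\in[0,1]$,
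\begin{equation}\label{costineq}
\sum_i\big(H(S_{s_i,t_i}v_i)-H(v_i)\big)\le\Theta,\qquad
\sum_i\Big\|\frac{j_{s_i,t_i}[\kappa]}{t_i-s_i}-f(\kappa)\Big\|_1^2\le M\Theta ,
\end{equation}
where $M$ depends only on $p_\pm$.
\end{lem}

\begin{proof}
Fix $\delta>0$. The events $E^i=\{\sup_\eta\|j^N_{s_i,t_i}[\eta]-j_{s_i,t_i}[\eta]\|_\infty\le\delta\}$ are independent, and they contain $E_N$ for large $N$. It suffices to bound the probability of each. We drop the index $i$.

On $E$, the map $S^N$ sends the ball of centre $v$ and radius $\delta$ in $\cP$ into the ball of centre $Sv$ and radius $3\delta$. Since $\nu_{1/2}$ is invariant for the ASEP,
$$
\nu_{1/2}(\|\eta-v\|_*\le\delta)\;\p(E)\le\nu_{1/2}(\|\eta-Sv\|_*\le3\delta).
$$
Under $\nu_{1/2}$ the profile satisfies a large deviation principle with good rate function $H$ \cite[Theorem 5.1.2]{DZ}. Letting $N\to\infty$ and then $\delta\to0$ gives the first inequality.

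For the second, let $\tau=t-s$, let $\gp$ be continuous with $|\gp|\le1$, and suppose that $\alpha=\int\gp\,(j[\kappa]/\tau-f(\kappa))$ is positive. Start the ASEP from $\nu_\kappa$, independently of the clocks. With probability tending to one, $\|\eta-\kappa\|_*\le\delta$. On $E$ we then have $\|j^N[\eta]-j[\kappa]\|_\infty=O(\delta)$. For small $\delta$, and outside the event \eqref{mart}, the time average of $\int\gp\,(w^N-f(\kappa))$ therefore exceeds $\alpha/2$.

By Jensen's inequality and stationarity, the exponential moments of this time average are bounded by those at a fixed time. Hoeffding's inequality, applied to the even and the odd bonds, then gives $\limsup N^{-1}\log\p(E)\le-\alpha^2/M$. It remains to optimise over $\gp$.
\end{proof}

Set
$$
\Delta(s,t)=\int_\T\sup_{\kappa\in[0,1]}\big|j_{s,t}[\kappa](x)-(t-s)f(\kappa)\big|\,dx .
$$
Restrict $\kappa$ to the multiples of $1/n$ and use \eqref{P2} and \eqref{costineq}. For non-overlapping intervals of length at most $\tau\le\tau_0$ we get $\sum_i\Delta(s_i,t_i)\le M/n+Mn\sqrt{\tau\Theta}$. Hence, for a flow of finite cost,
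\begin{equation}\label{flat}
\sum_i\Delta(s_i,t_i)\to0\quad\text{uniformly as }\max_i(t_i-s_i)\to0 .
\end{equation}

\subsection{Paths driven by a flow}

\begin{definition}
A path $(u,Q,k)$ is \emph{driven} by the flow $j$ if there is a non-negative $m\in L^1([0,T]\times\T)$ such that, for all $x$ and $0\le t-s\le\tau_0$,
\begin{equation}\label{driven}
\big|Q_{s,t}(x)-j_{s,t}[u_s](x)\big|\le\int_s^t\!\!\int_{B(x,V(t-s))}m .
\end{equation}
\end{definition}

Orbits are driven, on their interval of definition, with $k=m=0$.

\begin{lem}\label{weak}
A path driven by a flow of finite cost satisfies $\partial_tQ=f(u)$.
\end{lem}

\begin{proof}
Comparing $u_t$ with the constant $u_t(x)$, we bound $|Q_{t,t+\tau}(x)-\tau f(u_t(x))|$ by
$$
\int_t^{t+\tau}\!\!\!\int_{B(x,V\tau)}\!m+4\int_{B(x,V\tau)}\!|u_t(y)-u_t(x)|\,dy+\sup_\kappa\big|j_{t,t+\tau}[\kappa](x)-\tau f(\kappa)\big| .
$$
Divide by $\tau$ and integrate in $(t,x)$. The first term gives $O(\tau)$. The second vanishes with $\tau$ by continuity of translations in $L^1$. The third is an average, over the shifts of a grid of step $\tau$, of sums of the form \eqref{flat}.
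\end{proof}

\begin{lem}\label{closure}
Let $j^n\to j$ be flows and let $m\in L^1$. For each $n$ consider a partition $(t_i)$ of $[0,T]$, with mesh tending to $0$, profiles $u_i$, and functions $Q_i,k_i$ such that
$$
u_{i+1}-u_i=-\partial_xQ_i+k_i,\qquad|k_i|\le\int_{t_i}^{t_{i+1}}m\,dt,\qquad e_n:=\sum_i\big\|Q_i-j^n_{t_i,t_{i+1}}[u_i]\big\|_\infty\to0 .
$$
Suppose that $u_i-u_{t_i}$ and $\sum_{l<i}Q_l-Q_{t_i}$ tend to $0$ uniformly, in $\|\cdot\|_*$ and $\|\cdot\|_\infty$ respectively, for a path $(u,Q,k)$. Then this path is driven by $j$.
\end{lem}

\begin{proof}
Let $s=t_a<t=t_b$ with $t-s\le\tau_0$. By \eqref{P1}, the difference $\sum_{a\le i<b}Q_i-j^n_{s,t}[u_a]$ equals
$$
\sum_{a\le i<b}\big(Q_i-j^n_{t_i,t_{i+1}}[u_i]\big)+\sum_{a\le i<b}\big(j^n_{t_{i+1},t}[u_{i+1}]-j^n_{t_{i+1},t}[S^n_{t_i,t_{i+1}}u_i]\big).
$$
Moreover $u_{i+1}-S^n_{t_i,t_{i+1}}u_i=k_i-\partial_x(Q_i-j^n_{t_i,t_{i+1}}[u_i])$. By \eqref{P2}, the value of the difference at $x$ is bounded by $9e_n+4\int_s^t\int_{B(x,V(t-s))}m$. Let $n\to\infty$.
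\end{proof}

The next lemma, proved in the Appendix, replaces the uniqueness theorem of \cite{BL}.

\begin{lem}\label{contraction}
Let $a,b\ge0$ be bounded functions on $[0,T]\times\T$. Let $u$ and $v$ be driven by the same flow, with $u_0=v_0$ and with sources
$$
a(1-u)-bu+r\qquad\text{and}\qquad a(1-v)-bv .
$$
Then, for all $t$,
$$
\|u_t-v_t\|_1+\int_0^t\!\!\int(a+b)|u-v|\le\iint|r| .
$$
\end{lem}

\subsection{Local equilibrium}

Let $\hat\rho^N$ be the average of $\rho^N$ over the $2\ell_N+1$ nearest sites, and write $\tilde\psi(\alpha)=\nu_\alpha(\psi)$.

\begin{lem}\label{LE}
There are $\ell_N\to\infty$ and events $\cG_N\subset\cC_N$ with negligible complements which have the following property. Choose an outcome in each $\cG_N$, along a subsequence. Suppose that $j^N$ converges to a flow $j$ of finite cost and that $K^{\pm,N}\to k^\pm dt\,dx$. Then, along a further subsequence, $(\rho^N,Q^N)$ converges uniformly to some $(u,Q)$, and $(u,Q,k^+-k^-)$ is a path driven by $j$ with $u_0=\gamma$. Moreover $\hat\rho^N\to u$ in $L^1$, and $\psi^N\to\tilde\psi(u)$ weakly for $\psi=c\,\eta_0$ and $\psi=c\,(1-\eta_0)$.
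\end{lem}

\begin{proof}
We first recall the one-block estimate. Let
$$
W_\ell(\eta)=\frac1N\sum_x\Big|\frac1{2\ell+1}\sum_{|y|\le\ell}\psi(\theta_{x+y}\eta)-\tilde\psi\Big(\frac1{2\ell+1}\sum_{|y|\le\ell}\eta_{x+y}\Big)\Big| .
$$
By the Feynman--Kac formula in $L^2(\nu_{1/2})$, for every $a>0$,
$$
\frac1N\log\mathbb E\,e^{aN\int_0^TW_\ell\,dt}\le\log2+T\max c+T\sup_{\nu_{1/2}(F^2)=1}\big\{a\,\nu_{1/2}(W_\ell F^2)-\mathcal D(F)\big\},
$$
where $\mathcal D(F)=\frac{p_++p_-}4\sum_x\nu_{1/2}\big((F(\eta^{x,x+1})-F(\eta))^2\big)$. Only the functions with $\mathcal D(F)=O(a)$ matter. For these, the marginal of $F^2\nu_{1/2}$ on a fixed box, averaged over translations, becomes exchangeable as $N\to\infty$. By the equivalence of ensembles, $\nu_{1/2}(W_\ell F^2)$ vanishes as $N\to\infty$ and then $\ell\to\infty$, as in \cite[Chapter 5]{KL}.

Since $a$ is arbitrary, we can choose $\ell_N\to\infty$ slowly so that $\int_0^TW_{\ell_N}dt=o(1)$ outside a negligible event, for the two functions $\psi$ of the statement and for $\psi=w$. We let $\cG_N$ be the part of $\cC_N$ where this holds and where, in accordance with \eqref{mart}, $\int Q^N_T-\iint w^N=o(1)$.

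Comparison with the empty configuration in Lemma \ref{coupling} shows that $Q^N$ is asymptotically equicontinuous in time. By the microscopic conservation law it is so in space, and $\rho^N$ is so in time. Hence a subsequence converges to a path. Comparison with the evolution without flips gives \eqref{driven} with $m=k^++k^-$.

By Lemma \ref{weak},
$$
\iint f(u)=\int Q_T=\lim_N\iint f(\hat\rho^N).
$$
As $\hat\rho^N\to u$ weakly and $f(\alpha)=\alpha-\alpha^2$, the convergence holds in $L^2$. The one-block estimate then identifies the weak limit of $\psi^N$.
\end{proof}

\section{Large deviation upper bound}\label{sec:upper}

We first bound the entropy production of the orbits of a flow. We then add a regular source by a splitting scheme, and we reach general sources with Lemma \ref{contraction}.

\subsection{The entropy production of a flow}

Let $j$ be realised at cost $\Theta$. Let $\Gamma(s,t)$ be the supremum of $\sum_i(H(S_{t_i,t_{i+1}}v_i)-H(v_i))$ over the partitions of $[s,t]$ and over the profiles $v_i$. By Lemma \ref{cost}, the sum of $\Gamma$ over non-overlapping intervals is at most $\Theta$.

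\begin{prop}\label{entropy}
Let $v^1,v^2$ be orbits on $[s,t]$, and let $\gp^1,\gp^2\in C^1([s,t]\times\T;[0,1])$ have disjoint supports. Then
$$
\sum_{\alpha=1,2}\Big\{\Big[\int\gp^\alpha h(v^\alpha)\Big]_s^t-\int_s^t\!\!\int\big(\partial_t\gp^\alpha\,h(v^\alpha)+\partial_x\gp^\alpha\,g(v^\alpha)\big)\Big\}\le\Gamma(s,t).
$$
In particular $\sigma(v^1)$ is a measure whose positive part has mass at most $\Theta$.
\end{prop}

\begin{proof}
\noindent{\bf Step 1.} Fix one time step, of length $\tau\le\tau_0$, and drop it from the notation. Let $G=\sup_{z\in\cP}(H(Sz)-H(z))$. Take $v\in\cP$, $\gp\in C^1(\T;[0,1])$ and $\bar v\in C^1(\T;(0,1))$. Set $\lambda=h'(\bar v)$ and $d=\|v-\bar v\|_1$. We claim that
\begin{equation}\label{onestep}
\int\gp\,\big(h(Sv)-h(v)\big)-\tau\int\gp'g(\bar v)\le G+M\tau\big(\sqrt d+\|\lambda\|_\infty d\big)+M'(\tau^2+\Delta),
\end{equation}
where $M$ depends on $\|\gp'\|_\infty$, and $M'$ depends also on $\|\lambda\|_{C^1}$.

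For almost every $r\in(0,1)$ the set $D=\{\gp>r\}$ has a finite boundary. Let $z=v$ on $D$ and $z=\bar v$ on $D^c$, and let $\beta(y)=\|v-\bar v\|_{L^1(B(y,2V\tau))}$. We have
$$
G\ge\int_D\big(h(Sv)-h(v)\big)+\int_D\big(h(Sz)-h(Sv)\big)+\int_{D^c}\big(h(Sz)-h(\bar v)\big).
$$
In $D$, the profiles $Sz$ and $Sv$ agree at distance more than $V\tau$ from $\partial D$. Since $h$ is $\frac12$-H\"older, \eqref{L1loc} shows that the second integral is at least $-M\sum_{y\in\partial D}\sqrt{\tau\beta(y)}$.

By convexity, the third integral is at least $-\int_{D^c}\lambda\,\partial_xj[z]$. Put $e=j[\bar v]-\tau f(\bar v)$. By \eqref{P2}, $\|e\|_1\le M'\tau^2+\Delta$. On $D^c$, the function $j[z]-j[\bar v]$ vanishes at distance more than $V\tau$ from $\partial D$ and is $O(\tau)$ elsewhere. At $y\in\partial D$ it is bounded by $4\beta(y)$. Since $\lambda\,\partial_xf(\bar v)=\partial_xg(\bar v)$, an integration by parts bounds the third integral from below by
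$$
\tau\int_D\partial_xg(\bar v)-\|\lambda'\|_\infty\big(\|e\|_1+M\tau^2\,\#\partial D\big)-\|\lambda\|_\infty\sum_{y\in\partial D}\big(|e(y)|+4\beta(y)\big).
$$
Now integrate over $r$. By the coarea formula, $\int_0^1\sum_{y\in\partial D}F(y)\,dr\le\int F|\gp'|$ for $F\ge0$. As $\int\beta=4V\tau d$, this gives \eqref{onestep}.

\medskip
\noindent{\bf Step 2.} Let $\gp=\gp^1+\gp^2$, and let $v$ be a function which agrees with $v^\alpha$ on a neighbourhood of the support of $\gp^\alpha$, for $\alpha=1,2$. Given $\eps>0$, choose a smooth $\bar v(t,x)$, with values in $[\eps,1-\eps]$, at $L^1$ distance at most $M\eps$ from $v$. Then $|\lambda|\le\log(1/\eps)$.

Partition $[s,t]$ by a grid of step $\tau$ with a uniformly distributed shift. For small $\tau$, locality gives $S_{t_i,t_{i+1}}v_{t_i}=v_{t_{i+1}}$ on the support of $\gp_{t_i}$. Apply \eqref{onestep} at each step to $v_{t_i},\gp_{t_i},\bar v_{t_i}$, sum by parts in $i$, and average over the shift. The terms $G$ add up to at most $\Gamma(s,t)$. The terms containing $M'$ vanish as $\tau\to0$, by \eqref{flat}. We obtain
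$$
\Big[\int\gp\,h(v)\Big]_s^t-\int_s^t\!\!\int\big(\partial_t\gp\,h(v)+\partial_x\gp\,g(\bar v)\big)\le\Gamma(s,t)+M\big(\sqrt\eps+\eps\log(1/\eps)\big).
$$
Let $\eps\to0$.
\end{proof}

\subsection{Regular reaction rates}

The function $\chi(\alpha)=(1-\alpha)h'(\alpha)$ is concave and bounded above on $[0,1]$, with $\chi(0)=-\infty$ and $\chi(1)=0$. Note that
$$
h'(v)\big(a(1-v)-bv\big)=a\chi(v)+b\chi(1-v).
$$

\begin{lem}\label{regular}
Let $j$ be realised at cost $\Theta$, and let $a,b$ be continuous and positive. There is a unique path $v$ driven by $j$ with $v_0=\gamma$ and with source $a(1-v)-bv$. For every $\gp$ as in \eqref{I1},
\begin{equation}\label{regent}
\langle\sigma(v),\gp\rangle\le\Theta+\iint\gp\,\big(a\chi(v)+b\chi(1-v)\big).
\end{equation}
\end{lem}

\begin{proof}
Uniqueness follows from Lemmas \ref{contraction} and \ref{weak}. For existence let $\tau=T/n$, $t_i=i\tau$, $v_0=\gamma$, and define
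$$
v^-_{i+1}=S_{t_i,t_{i+1}}v_i,\qquad v_{i+1}=v^-_{i+1}+\tau\big(a(1-v_{i+1})-b\,v_{i+1}\big),
$$
with $a,b$ evaluated at time $t_{i+1}$. This implicit step gives $0<v_{i+1}<1$. Let $v^\tau_t=S_{t_i,t}v_i$ on $[t_i,t_{i+1})$, and let $Q^\tau$ be the sum of the currents of these orbits.

By equicontinuity, a subsequence of $(v^\tau,Q^\tau)$ converges uniformly to a path $(v,Q)$ with source $a(1-v)-bv$. It is driven by $j$, by Lemma \ref{closure}. Lemma \ref{weak} applies both to the orbits and to the limit, so $\iint f(v^\tau)\to\iint f(v)$. Hence $v^\tau\to v$ in $L^2$.

We apply Proposition \ref{entropy} on each $[t_i,t_{i+1}]$ and add the inequalities. By convexity, $h(v_i)-h(v_i^-)\le h'(v_i)(v_i-v_i^-)$. Therefore
$$
\langle\sigma(v^\tau),\gp\rangle\le\Theta+\tau\sum_i\int\gp_{t_i}\big(a_{t_i}\chi(v_i)+b_{t_i}\chi(1-v_i)\big).
$$
The left side converges to $\langle\sigma(v),\gp\rangle$. The right side is upper semicontinuous for weak convergence, because $\chi$ is concave. This proves \eqref{regent}.
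\end{proof}

\begin{lem}\label{approx}
Let $(u,Q,k^+-k^-)$ be driven by a flow of finite cost, with $u_0=\gamma$ and $I_2(u,k^+,k^-)<\infty$. There are continuous positive $a_n,b_n$ such that the paths $(v_n,Q_n)$ of Lemma \ref{regular}, with $k_n^+=a_n(1-v_n)$ and $k^-_n=b_nv_n$, have the following properties.

\emph{(i)} $\sup_t\|v_{n,t}-u_t\|_1\to0$, $Q_n\to Q$ uniformly, and $k_n^\pm\to k^\pm$ in $L^1$.

\emph{(ii)} $I_2(v_n,k_n^+,k_n^-)\to I_2(u,k^+,k^-)$.

\emph{(iii)} The functions $k^+\log(1-u)$ and $k^-\log u$ are integrable and, for bounded $\gp\ge0$,
$$
\limsup_n\iint\gp\,\big(a_n\chi(v_n)+b_n\chi(1-v_n)\big)\le\iint\gp\,\big(k^+h'(u)-k^-h'(u)\big),
$$
where the right side is well defined in $[-\infty,\infty)$.
\end{lem}

\begin{proof}
As $I_2<\infty$, we can write $k^+=a(1-u)$ and $k^-=bu$, with
$$
\iint(1-u)\,a\log_+a+u\,b\log_+b<\infty .
$$
Let $\bar a_n=(a\wedge n)\vee n^{-2}$. Choose a continuous $a_n$ with values in $[n^{-2},n]$ and $\iint|a_n-\bar a_n|\le n^{-2}$. Define $b_n$ likewise. Then
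$$
\delta_n:=\iint(1-u)|a_n-a|+u|b_n-b|\qquad\text{satisfies}\qquad\delta_n\log n\to0 .
$$
Lemma \ref{contraction} gives
\begin{equation}\label{key}
\sup_t\|v_{n,t}-u_t\|_1\le\delta_n,\qquad\iint(a_n+b_n)|v_n-u|\le\delta_n .
\end{equation}
This proves (i), the convergence of $Q_n$ following from \eqref{conservation} and Lemma \ref{weak}. For (ii) and (iii) we treat the creation terms, the others being symmetric.

The integrand of $I_2$ is $F(a_n,v_n)$, where $F(a,v)=(1-v)\Phi(a\,|\,c_+(v))$. Since $c_+$ is smooth and bounded below,
$$
|F(a_n,v_n)-F(a_n,u)|\le M(1+a_n\log n)|v_n-u|,\qquad|F(a_n,u)-F(\bar a_n,u)|\le M\log n\,|a_n-\bar a_n| .
$$
Both bounds tend to $0$ in $L^1$. Moreover $F(\bar a_n,u)\to F(a,u)$ in $L^1$ by dominated convergence. This gives (ii).

For (iii), first note that $-k^+\log(1-u)=k^+\log a-k^+\log k^+\le k^+\log_+a+1$, which is integrable. With $\omega(z)=-z\log z$ we have
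$$
a_n\chi(v_n)=k_n^+\log v_n+a_n\,\omega(1-v_n).
$$
The first term is non-positive, and Fatou's lemma applies to it. For the second we use $|\omega(z)-\omega(z')|\le M\log n\,(|z-z'|+n^{-2})$ on $[0,1]$. By \eqref{key} we may replace $v_n$ by $u$, and then $a_n$ by $\bar a_n$. Dominated convergence gives the limit $-k^+\log(1-u)$ in $L^1$.
\end{proof}

\subsection{Splitting the cost}

\begin{prop}\label{extraction}
Suppose that events $F_N$ cost at most $\Theta<\infty$ along a subsequence. Then, along a further subsequence, there are non-empty events $F_N'\subset F_N$ on which $X^N$ converges uniformly to some $X$ with $I(X)\le\Theta$.
\end{prop}

\begin{proof}
For continuous $G^\pm$ set
$$
\Lambda_N=K^{+,N}(G^+)+K^{-,N}(G^-)-\iint\big(c(1-\eta_0)\big)^N(e^{G^+}-1)+(c\,\eta_0)^N(e^{G^-}-1),
$$
where, in the last integral, $G^\pm$ are evaluated at $(t,\lfloor Ny\rfloor/N)$. Then $e^{N\Lambda_N}$ has mean one \emph{conditionally on the clocks}.

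The number of flips is dominated by a Poisson variable of mean $NT\max c$. We may therefore assume that $F_N\subset\cG_N$ and that the masses of $K^{\pm,N}$ are bounded on $F_N$. By the selection principle we may also assume that $j^N\to j$ and $K^{\pm,N}\to K^\pm$ uniformly on $F_N$. Taking $G^\pm=G\ge0$, we get
$$
(K^++K^-)(G)\le\Theta+\max c\iint(e^G-1).
$$
Hence $K^\pm=k^\pm dt\,dx$.

Let $\delta_N\to0$ be a bound for the distance between $j^N$ and $j$ on $F_N$. Let $E_N\supset F_N$ be the clock event on which $\cC_N$ holds and this distance is at most $\delta_N$. Along a subsequence, $-N^{-1}\log\p(E_N)$ converges to some $\Theta_1\le\Theta$, and $j$ is realised at cost $\Theta_1$. By Lemma \ref{LE} and a last selection, $X^N$ converges uniformly on $F_N$ to some $X=(u,Q,K^+,K^-)$ which is driven by $j$. By the same lemma, $\Lambda_N$ converges uniformly on $F_N$ to
$$
\Lambda=\iint k^+G^++k^-G^--C(u)(e^{G^+}-1)-A(u)(e^{G^-}-1).
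$$
Conditioning on the clocks gives $\p(F_N)\le\p(E_N)\,e^{-N\Lambda+o(N)}$. The supremum of $\Lambda$ over $G^\pm$ is $I_2$, so that
$$
\Theta_1+I_2(u,k^+,k^-)\le\Theta .
$$

Now apply \eqref{regent} to the paths $v_n$ of Lemma \ref{approx} and let $n\to\infty$:
$$
\langle\sigma(u),\gp\rangle\le\Theta_1+\iint\gp\,\big(k^+h'(u)-k^-h'(u)\big).
$$
Let $\gp$ be a function of time only, of total variation $2$, which increases to $1$ on $(0,T)$. The left side stays bounded, so $k^+\log u$ and $k^-\log(1-u)$ are integrable. Together with Lemma \ref{weak}, this shows that $X\in\cA$. The last inequality then reads $I_1\le\Theta_1$.
\end{proof}

The bound of Theorem \ref{upper} follows by taking $F_N=\{X^N\in\mathcal F\}$ along a subsequence which achieves the upper limit. The compactness of the level sets is proved at the end of Section \ref{sec:lower}.

\section{Large deviation lower bound}\label{sec:lower}

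Given $X$ with $I(X)<\infty$, we construct a flow of cost $I_1$ which drives it. We then modify the flip rates conditionally on the clocks.

\subsection{Reversed entropy solutions}

We use two classical facts about the equation $\partial_tU+\partial_xf(U)=0$ with $0\le U\le1$.
\begin{itemize}
\item[(E1)] Let $Z$ be a Lipschitz viscosity solution of $\partial_tZ=f(-\partial_xZ)$, with $-\partial_xZ\in[0,1]$. Then $Z(t,x)$ is given by the Hopf--Lax formula in terms of $Z(0,\cdot)$ on $[x-t,x+t]$. The function $U=-\partial_xZ$ is the entropy solution with datum $-\partial_xZ(0,\cdot)$, and it is continuous in time with values in $L^1_{\rm loc}$. See \cite{CL} and \cite[Chapter XI]{Da}.
\item[(E2)] Let $U$ be an entropy solution and $t>0$. Every point $(t,x)$ is joined to time $0$ by a segment of slope $f'(\kappa)$, for some $\kappa$, along which both one-sided limits of $U$ equal $\kappa$ at all intermediate times \cite[Section 11.1]{Da}.
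\end{itemize}
We denote by $j^0_\tau[v]$ the current, integrated up to time $\tau$, of the entropy solution with datum $v$. The next lemma is proved in the Appendix.

\begin{lem}\label{oneentropy}
Let $\Omega=(0,1)\times(-R,R)$, $u_n:\Omega\to[0,1]$ and $Z_n\in C(\bar\Omega)\cap W^{1,1}(\Omega)$. Suppose that $\partial_xZ_n=-u_n$, that $\partial_tZ_n-f(u_n)\to0$ in $L^1$, and that $Z_n\to Z$ uniformly. Suppose also that the $\sigma(u_n)$ are measures with $\sigma(u_n)^+(\Omega)\to0$. Then $Z$ is a viscosity solution of $\partial_tZ=f(-\partial_xZ)$, and $u_n\to-\partial_xZ$ in $L^1$.
\end{lem}

Let $(u,Q,k)$ be a path with $\partial_tQ=f(u)$. Its \emph{blow-up} at $(t,x)$ and at scale $\tau$ is the function $u(t+\tau r,x+\tau y)$, together with the height
\begin{equation}\label{blow}
Z(r,y)=\frac1\tau\Big(Q_{t,t+\tau r}(x)-\int_x^{x+\tau y}u_{t+\tau r}\Big).
\end{equation}
By \eqref{conservation},
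\begin{equation}\label{blow2}
Z(r,y)-Z(0,y)=\frac1\tau\Big(Q_{t,t+\tau r}(x+\tau y)-\int_t^{t+\tau r}\!\!\int_x^{x+\tau y}k\Big).
\end{equation}
Consider a sequence of blow-ups on boxes in which the mass of $|k|$ is $o(\tau)$. Their heights are relatively compact for uniform convergence, and they satisfy the assumptions of Lemma \ref{oneentropy} on the derivatives. Arguing by contradiction and using (E1), we obtain the following statement. For every $\eps>0$ there is $\delta>0$ such that, for any such path and any $\tau\le\tau_0$,
\begin{equation}\label{light}
\big(\sigma(u)^++|k|\big)\big((t,t+\tau)\times B(x,2\tau)\big)\le\delta\tau\quad\Longrightarrow\quad\big|Q_{t,t+\tau}(x)-j^0_\tau[u_t](x)\big|\le\eps\tau .
\end{equation}

\begin{lem}\label{reversal}
Let $W$ be defined on $[s,t]\times\T$, and suppose that $W(s+t-r,-x)$ is an entropy solution. Every subsequence contains one along which a flow having $W$ as an orbit is realised at cost $H(W_t)-H(W_s)$.
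\end{lem}

\begin{proof}
By Proposition \ref{entropy} and \eqref{light}, the orbits of a flow of cost $0$ are entropy solutions. Events whose probability does not tend to $0$ cost $0$ along a subsequence. By the selection principle, we thus recover the hydrodynamic limit of \cite{R}: if $\xi^N\to v$, the ASEP started from $\xi^N$ converges in probability to the entropy solution with datum $v$.

Fix $\delta>0$ and a finite set $\mathcal R\subset[s,t]$ containing $s$ and $t$. Start the ASEP at time $s$ from $\nu_{1/2}$. Its law is invariant under the simultaneous reversal of time and space. Conditionally on $\|\eta_t-W_t\|_*\le\delta/2$, the hydrodynamic limit and Lemma \ref{coupling} (i) show that
$$
F=\{\|\eta_r-W_r\|_*\le\delta\text{ for all }r\in\mathcal R\}
$$
has probability tending to one. Hence $F$ costs at most $H(W_t)$.

Take deterministic configurations $\xi^N\to W_s$, and let $E$ be the clock event on which $\|S^N_{s,r}\xi^N-W_r\|_*\le3\delta$ for all $r\in\mathcal R$. By Lemma \ref{coupling} (i), $F$ is contained in the intersection of $E$ with the independent event $\{\|\eta_s-W_s\|_*\le\delta\}$. So $E$ costs at most
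$$
H(W_t)-\inf\{H(v):\|v-W_s\|_*\le\delta\}.
$$
Let $\delta\to0$ and let $\mathcal R$ become dense. A diagonal argument and the selection principle conclude the proof.
\end{proof}

\subsection{Construction of the flow for general trajectories}

From now on we fix $X=(u,Q,K^+,K^-)$ with $I(X)<\infty$. For each $t$ we choose configurations $\xi^N_t\to u_t$.

\begin{lem}\label{step}
For almost every $t$ and every $\eps>0$, there are arbitrarily small $\tau>0$ such that, along the full sequence, the events
$$
\big\{\|j^N_{t,t+\tau}[\xi^N_t]-Q_{t,t+\tau}\|_\infty\le3\eps\tau\big\}
$$
cost at most $\mu^+((t,t+\tau)\times\T)+\eps\tau$.
\end{lem}

\begin{proof}
\noindent{\bf Step 1.} \emph{Choice of the time.} Let $m=|k|+|h'(u)k|\in L^1$, so that $\sigma(u)^\pm+|k|\le\mu^\pm+m$. By Lebesgue's differentiation theorem, for almost every $t$ the measures $\tau^{-1}\mu^\pm((t,t+\tau)\times\cdot\,)$ converge weakly, as $\tau\to0$, to finite measures $\mu_t^\pm$. These are the disintegrations of the parts of $\mu^\pm$ whose time marginals are absolutely continuous. They are thus mutually singular for almost every $t$. Likewise $\tau^{-1}\int_t^{t+\tau}m$ converges to a measure without atoms, so that
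\begin{equation}\label{nosource}
\sup_x\int_t^{t+\tau}\!\!\int_{B(x,R\tau)}m=o(\tau)\qquad\text{for every }R .
\end{equation}
Fix such a time $t$, take $\delta$ from \eqref{light}, and let $\tau=\tau_n\to0$.

\medskip
\noindent{\bf Step 2.} \emph{Blow-up at the expensive points.} Call $x$ \emph{heavy} if
$$
\mu^+\big((t,t+\tau)\times B(x,2\tau)\big)>\delta\tau/2 .
$$
The number of heavy points at mutual distances larger than $4\tau$ is bounded in $n$. Passing to a subsequence, we find $R_0<\infty$ and convergent sequences of heavy points $x^1_n,\dots,x^\ell_n$ with two properties. Their mutual distances are much larger than $\tau$, and every heavy point lies within $R_0\tau$ of one of them. The case $\ell=0$ is allowed.

The limit of $x^i_n$ is an atom of $\mu^+_t$, hence not an atom of $\mu_t^-$. Therefore $\mu^-((t,t+\tau)\times B(x^i_n,R\tau))=o(\tau)$ for every $R$. Along a further subsequence, the heights \eqref{blow} at $(t,x^i_n)$ converge locally uniformly on $[0,1]\times\R$ to some $Z^i$. Put $U^i=-\partial_yZ^i$.

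The reflection $(r,y)\mapsto(1-r,-y)$, with the sign of the height reversed, changes $\sigma$ into $-\sigma$. By Lemma \ref{oneentropy} and \eqref{nosource}, $U^i(1-r,-y)$ is an entropy solution, and the blow-ups of $u$ converge to $U^i$ in $L^1_{\rm loc}$. Consequently the $\sigma(U^i)$ are non-negative measures and
$$
\sum_i\sigma(U^i)\big((0,1)\times\R\big)\le\mu_t^+(\T).
$$
Choose $R>R_0$ such that $\sum_i\sigma(U^i)(\{|y|\ge R\})\le\delta$.

\medskip
\noindent{\bf Step 3.} \emph{A reversed entropy solution on the torus.} By (E2), two segments along which $U^i$ is constant and continuous start from the points $r=0$, $y=\pm(R+V+4)$, and reach $r=1$. Their slopes are at most $1$ in absolute value. We define $W$ on $[t,t+\tau]\times\T$ as follows. Between the two rescaled segments around $x^i_n$, it is the rescaled copy of $U^i$. In each remaining gap, we interpolate linearly at time $t$ between the two boundary values, and we transport these values along characteristics. The gaps are much longer than $\tau$, so these characteristics do not cross. If $\ell=0$, we take $W$ constant.

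The function $W$ is a Lipschitz solution in the gaps, and its traces on the two sides of each segment agree. So it is the reversal of an entropy solution, and $\sigma(W)$ is carried by the copies of the $U^i$. For large $n$,
\begin{equation}\label{costW}
\Theta:=H(W_{t+\tau})-H(W_t)=\sigma(W)\big((t,t+\tau)\times\T\big)\le\mu^+\big((t,t+\tau)\times\T\big)+\eps\tau .
\end{equation}

\medskip
\noindent{\bf Step 4.} \emph{The action of the flow on $u_t$.} Let $j$ be any flow which is realised at cost $\Theta$ and has $W$ as an orbit. We claim that, for $n$ large, independently of $j$,
\begin{equation}\label{shadow}
\|j_{t,t+\tau}[u_t]-Q_{t,t+\tau}\|_\infty\le2\eps\tau .
\end{equation}

Suppose first that $x=x^i_n+\tau y$ with $|y|\le R+3$. Then $\|u_t-W_t\|_{*,B(x,V\tau)}=o(\tau)$. By \eqref{P2}, Lemma \ref{weak}, \eqref{blow2} and \eqref{nosource},
$$
j_{t,t+\tau}[u_t](x)=j_{t,t+\tau}[W_t](x)+o(\tau)=\tau\big(Z^i(1,y)-Z^i(0,y)\big)+o(\tau)=Q_{t,t+\tau}(x)+o(\tau).
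$$

Suppose next that $x$ is at distance more than $(R+3)\tau$ from all the $x^i_n$. Then $x$ is not heavy, so \eqref{light} applies to $u$ at $x$. Let $v$ be the orbit started from $u_t$ at time $t$. Apply Proposition \ref{entropy} to $W$ and $v$. Let $\gp^1$ increase to the indicator of the open boxes $(t,t+\tau)\times\{|x'-x^i_n|<R\tau\}$, and let $\gp^2$ be supported in $(t,t+\tau)\times\T$, outside their closures. By \eqref{costW} and the choice of $R$, the term with $\gp^1$ tends to at least $\Theta-\delta\tau$. Hence $\sigma(v)^+$ has mass at most $\delta\tau$ outside the closed boxes, and \eqref{light} applies to $v$ at $x$ as well. Both currents are thus within $\eps\tau$ of $j^0_\tau[u_t](x)$, which proves \eqref{shadow}.

By Lemma \ref{reversal}, such a flow is realised along a subsequence of any subsequence. The lemma follows from \eqref{costW} and \eqref{shadow}.
\end{proof}

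\begin{prop}\label{driving}
Every subsequence contains one along which a flow driving $(u,Q,k)$ is realised at cost $I_1(u,k)$.
\end{prop}

\begin{proof}
Fix $\eps>0$. By Vitali's covering theorem, finitely many disjoint intervals as in Lemma \ref{step}, of lengths at most $\eps$, cover $[0,T]$ up to a set of measure $\eps$. Complete them into a partition $(t_i)$ of mesh at most $\eps$. The corresponding events are independent, so their intersection costs at most $I_1+\eps T$. We select from it a flow $j^\eps$. On the uncovered intervals we use the bounds $|j^\eps_{s,t}|\le8V(t-s)$ and $|Q_{s,t}|\le(t-s)/4$. This gives
$$
\sum_i\big\|Q_{t_i,t_{i+1}}-j^\eps_{t_i,t_{i+1}}[u_{t_i}]\big\|_\infty\le M\eps .
$$
Let $j$ be a limit point of $j^\eps$ as $\eps\to0$. By a diagonal argument it is realised at cost $I_1$. By Lemma \ref{closure} it drives $(u,Q,k)$.
\end{proof}

\subsection{The modified dynamics}

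We now prove Theorem \ref{lower}. Let $X\in\mathcal O$ with $I(X)<\infty$, and let $\eps>0$. It is enough to show that every subsequence contains one along which $\{X^N\in\mathcal O\}$ costs at most $I(X)+\eps$.

Let the clock events $E_N$ realise the flow $j$ of Proposition \ref{driving}. By Lemma \ref{approx}, there are continuous positive $a,b$ such that the path $v$ of Lemma \ref{regular}, with the currents $a(1-v)$ and $bv$, defines a point $Y\in\mathcal O$ with $I_2(Y)\le I_2(X)+\eps$.

Define a law $\tilde\p$ as follows. The clocks are conditioned on $E_N$. Given the clocks, the flip rate at site $x$ is multiplied by
$$
e^{G}=\frac{a}{c_+(\hat\rho^N)}\quad\text{if }\eta_x=0,\qquad e^{G}=\frac{b}{c_-(\hat\rho^N)}\quad\text{if }\eta_x=1,
$$
all functions being evaluated at $(t,x/N)$. The function $G$ is bounded, and
$$
\frac{d\tilde\p}{d\p}=\frac{\mathbf 1_{E_N}}{\p(E_N)}\,e^{N\Lambda_N},\qquad
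N\Lambda_N=\sum_{\text{flips}}G-\int_0^T\sum_xc(\theta_x\eta_t)(e^G-1)\,dt ,
$$
where $G$ is evaluated just before each flip. The relative entropy of $\tilde\p$ with respect to $\p$ is $O(N)$, so $\tilde\p(\cG_N)\to1$.

Conditionally on the clocks, the compensated sums over the flips are martingales, of variance $O(1/N)$ after division by $N$. There are therefore events $F_N\subset E_N\cap\cG_N$, with $\tilde\p(F_N)\to1$, on which $N^{-1}\sum_{\rm flips}G$ and each $K^{\pm,N}(\gp)$, $\gp$ continuous, differ from their compensators by $o(1)$.

Choose an outcome in each $F_N$. The limit points of $K^{\pm,N}$ have bounded densities, so Lemma \ref{LE} applies. Any limit point $v'$ of the density is driven by $j$. As $\hat\rho^N$ converges strongly and $\psi^N$ weakly, the limiting currents are
$$
\frac{a\,C(v')}{c_+(v')}=a(1-v'),\qquad\frac{b\,A(v')}{c_-(v')}=b\,v' .
$$
By the uniqueness in Lemma \ref{regular}, $v'=v$. The same convergences give $\Lambda_N\to I_2(Y)$. Since the outcomes were arbitrary, $X^N\to Y$ and $\Lambda_N\to I_2(Y)$ uniformly on $F_N$. For large $N$ we conclude that
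$$
\p(X^N\in\mathcal O)\ge\p(F_N)\ge\p(E_N)\,e^{-NI_2(Y)-o(N)}\,\tilde\p(F_N)\ge e^{-N(I(X)+\eps)-o(N)} .
$$
This proves Theorem \ref{lower}.

\medskip

It remains to check that the level sets of $I$ are compact. Let $I(X_n)\le\Theta$ for all $n$. By Theorem \ref{lower}, there are $N_n\uparrow\infty$ such that $X^{N_n}$ lies within $1/n$ of $X_n$ with probability at least $e^{-N_n(\Theta+1/n)}$. By Proposition \ref{extraction}, a subsequence of $X_n$ converges to some $X$ with $I(X)\le\Theta$. This completes the proof of Theorem \ref{upper}.

\section{The density large deviations}\label{sec:density}

We prove Theorem \ref{density}. By the contraction principle \cite[Theorem 4.2.1]{DZ}, $\mathcal I(\rho)$ is the infimum of $I$ over the currents. In the diffusive case \cite{BL}, this infimum balances the two currents against each other. Here the constraint $\partial_tQ=f(\rho)$ determines $Q$, and hence $k=k^+-k^-$, in terms of $\rho$. The conditions on $\rho$ in Theorem \ref{density} are thus necessary for $\mathcal I(\rho)<\infty$, and $I_1$ does not depend on the remaining freedom.

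Suppose that these conditions hold. On the set $\{\rho\in\{0,1\}\}$, the integrability conditions force $k=k^+=k^-=0$, and the integrand of $I_2$ equals $C+A$. Elsewhere, we minimise $\Phi(k^+|C)+\Phi(k^-|A)$ under the constraint $k^+-k^-=k$. The minimum is reached when $k^+k^-=AC$, that is, for
$$
k^\pm=\tfrac12\big(\sqrt{k^2+4AC}\pm k\big).
$$
Its value is the integrand in Theorem \ref{density}. For this choice, $k^\pm\le|k|+M\sqrt{f(\rho)}$. Since $\sqrt f\,h'$ is bounded, $k^\pm h'(\rho)$ are integrable. The minimiser therefore belongs to $\cA$, and the theorem follows.

\section{Appendix: Stability of the weak solutions}

\subsection{Proof of Lemma \ref{contraction}}

Let $z=u-v$. Its source is $r-(a+b)z$. Fix $n$ and a partition $(t_i)$ of $[0,t]$ with mesh $\tau\le\tau_0$. Let $e_i$ be the sum, for the two paths, of the suprema in $x$ of the left side of \eqref{driven} on $[t_i,t_{i+1}]$. For some $m\in L^1$,
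$$
\sum_ie_i\le\int_0^T\sup_x\int_{B(x,V\tau)}m_s\;ds ,
$$
and this tends to $0$ with $\tau$ by dominated convergence.

Let $D_i$ be a union of at most $n$ arcs which achieves $[z_{t_{i+1}}]_n$. By \eqref{conservation} and \eqref{P1},
\begin{align*}
[z_{t_{i+1}}]_n&\le\int_{D_i}\big(S_{t_i,t_{i+1}}u_{t_i}-S_{t_i,t_{i+1}}v_{t_i}\big)+2ne_i+\int_{t_i}^{t_{i+1}}\!\!\int_{D_i}\big(r-(a+b)z\big)\\
&\le[z_{t_i}]_n+2ne_i+\int_{t_i}^{t_{i+1}}\!\!\int r_+-\int_{t_i}^{t_{i+1}}\!\!\int_{D_i}(a+b)z .
\end{align*}
The function $z_+-\mathbf 1_{D_i}z$ is non-negative. Hence, at each time $s\in[t_i,t_{i+1}]$,
$$
\int_{D_i}(a+b)z_s\ge\int(a+b)(z_s)_+-\|a+b\|_\infty\Big(\|(z_s)_+\|_1-\int_{D_i}z_s\Big).
$$
Since $z$ is continuous in time for $\|\cdot\|_*$, we have $\int_{D_i}z_s=[z_s]_n+o(1)$ uniformly as $\tau\to0$. Summing over $i$ and letting $\tau\to0$, we get
$$
[z_t]_n+\int_0^t\!\!\int(a+b)z_+\le\iint r_++\|a+b\|_\infty\int_0^t\big(\|(z_s)_+\|_1-[z_s]_n\big)\,ds .
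$$
The last term vanishes as $n\to\infty$. Adding the same inequality for $-z$ proves the lemma. \qed

\subsection{Proof of Lemma \ref{oneentropy}}

We follow \cite{DOW}. We give the argument because $h'$ is unbounded and the equation holds only approximately.

The function $Z$ is Lipschitz. By concavity of $f$, $\partial_tZ\le f(-\partial_xZ)$ almost everywhere. As the Hamiltonian is convex, $Z$ is a viscosity subsolution.

Let $\zeta$ be smooth, and suppose that $Z-\zeta$ has a local minimum at a point $P_0$. We may assume that the minimum is $0$ and that $(Z-\zeta)(P)\ge|P-P_0|^2$ in a ball around $P_0$. For small $\delta>0$, define $\gp_n=(\delta-Z_n+\zeta)_+$ in this ball and $\gp_n=0$ outside. For large $n$, $\gp_n$ is continuous and belongs to $W^{1,1}$. The set $\Omega_n=\{\gp_n>0\}$ lies within $\sqrt{2\delta}$ of $P_0$, and its measure is bounded below uniformly in $n$. Denote by $\langle\cdot\rangle$ the average over $\Omega_n$.

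Since $\int\nabla\gp_n=0$, we have
\begin{equation}\label{means}
\langle f(u_n)\rangle=\partial_t\zeta(P_0)+O(\sqrt\delta)+o(1),\qquad\langle u_n\rangle=-\partial_x\zeta(P_0)+O(\sqrt\delta).
\end{equation}
By mollification, $\gp_n$ is an admissible test function for $\sigma(u_n)$. Using \eqref{means},
\begin{align*}
\frac1{|\Omega_n|}\int\gp_n\,d\sigma(u_n)&=\big\langle h(u_n)\,\partial_t(Z_n-\zeta)+g(u_n)\,\partial_x(Z_n-\zeta)\big\rangle\\
&=\operatorname{Cov}\big(h(u_n),f(u_n)\big)-\operatorname{Cov}\big(g(u_n),u_n\big)+O(\sqrt\delta)+o(1).
\end{align*}
The left side is at most $o(1)$, because $\sigma(u_n)^+(\Omega)\to0$.

On the other hand, $g'=h'f'$, $f''=-2$ and $h''\ge4$. For $\alpha,\beta\in[0,1]$ this gives
\begin{multline*}
\big(h(\alpha)-h(\beta)\big)\big(f(\alpha)-f(\beta)\big)-\big(g(\alpha)-g(\beta)\big)(\alpha-\beta)\\
=\int_\beta^\alpha\!\!\int_\beta^\alpha\big(h'(y)-h'(y')\big)(y-y')\,dy\,dy'\ge\tfrac23(\alpha-\beta)^4 .
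\end{multline*}
Averaging over two independent values of $u_n$, we see that the difference of the covariances is at least $\operatorname{Var}(u_n)^2$. Hence $\operatorname{Var}(u_n)\le M\delta^{1/4}+o(1)$.

Now $\langle f(u_n)\rangle=f(\langle u_n\rangle)-\operatorname{Var}(u_n)$. Letting $n\to\infty$ and then $\delta\to0$ in \eqref{means} yields $\partial_t\zeta=f(-\partial_x\zeta)$ at $P_0$. So $Z$ is also a supersolution.

Being a Lipschitz viscosity solution, $Z$ solves the equation almost everywhere. Thus $u_n\to-\partial_xZ$ and $f(u_n)\to f(-\partial_xZ)$ weakly. As $f$ is quadratic, $u_n$ converges strongly. \qed

\begin{thebibliography}{99}

\bibitem{BBMN} G. Bellettini, L. Bertini, M. Mariani, M. Novaga, \emph{$\Gamma$-entropy cost for scalar conservation laws}, Arch. Ration. Mech. Anal. 195 (2010), 261--309.

\bibitem{BL} T. Bodineau, M. Lagouge, \emph{Large deviations of the empirical currents for a boundary driven reaction diffusion model}, Ann. Appl. Probab. 22 (2012), 2282--2319; arXiv:1009.0428.

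\bibitem{BM} M. Bramson, T. Mountford, \emph{Stationary blocking measures for one-dimensional nonzero mean exclusion processes}, Ann. Probab. 30 (2002), 1082--1130.

\bibitem{CL} M. G. Crandall, P.-L. Lions, \emph{Viscosity solutions of Hamilton--Jacobi equations}, Trans. Amer. Math. Soc. 277 (1983), 1--42.

\bibitem{Da} C. M. Dafermos, \emph{Hyperbolic conservation laws in continuum physics}, 4th ed., Springer, 2016.

\bibitem{DDV} S. Das, D. Dauvergne, B. Vir\'ag, \emph{Upper tail large deviations of the directed landscape}, arXiv:2405.14924.

\bibitem{DOW} C. De Lellis, F. Otto, M. Westdickenberg, \emph{Minimal entropy conditions for Burgers equation}, Quart. Appl. Math. 62 (2004), 687--700.

\bibitem{DZ} A. Dembo, O. Zeitouni, \emph{Large deviations techniques and applications}, 2nd ed., Springer, 1998.

\bibitem{J} L. Jensen, \emph{Large deviations of the asymmetric simple exclusion process in one dimension}, Ph.D. thesis, New York University, 2000.

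\bibitem{JLV} G. Jona-Lasinio, C. Landim, M. E. Vares, \emph{Large deviations for a reaction diffusion model}, Probab. Theory Related Fields 97 (1993), 339--361.

\bibitem{KL} C. Kipnis, C. Landim, \emph{Scaling limits of interacting particle systems}, Springer, 1999.

\bibitem{KOV} C. Kipnis, S. Olla, S. R. S. Varadhan, \emph{Hydrodynamics and large deviation for simple exclusion processes}, Comm. Pure Appl. Math. 42 (1989), 115--137.

\bibitem{LO} X. Lamy, F. Otto, \emph{On the regularity of weak solutions to Burgers' equation with finite entropy production}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem{LT} C. Landim, K. Tsunoda, \emph{Hydrostatics and dynamical large deviations for a reaction-diffusion model}, Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018), 51--74.

\bibitem{M} M. Mariani, \emph{Large deviations principles for stochastic scalar conservation laws}, Probab. Theory Related Fields 147 (2010), 607--648.

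\bibitem{PFF} A. Parmeggiani, T. Franosch, E. Frey, \emph{Phase coexistence in driven one-dimensional transport}, Phys. Rev. Lett. 90 (2003), 086601.

\bibitem{QT} J. Quastel, L.-C. Tsai, \emph{Hydrodynamic large deviations of TASEP}, arXiv:2104.04444.

\bibitem{R} F. Rezakhanlou, \emph{Hydrodynamic limit for attractive particle systems on $\Z^d$}, Comm. Math. Phys. 140 (1991), 417--448.

\bibitem{V} S. R. S. Varadhan, \emph{Large deviations for the asymmetric simple exclusion process}, Adv. Stud. Pure Math. 39 (2004), 1--27.

\bibitem{Vi} Y. Vilensky, \emph{Large deviation bounds for the totally asymmetric simple exclusion process}, Ph.D. thesis, New York University, 2008.

\bibitem{XZ} L. Xu, L. Zhao, \emph{Hydrodynamics for asymmetric simple exclusion on a finite segment with Glauber-type source}, arXiv:2402.11921.

\end{thebibliography}

\end{document}
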